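\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\eE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\trdeg}{tr.deg}

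\title{Abel-Jacobi invariants of rigid sheaves on Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for all but countably many Calabi-Yau 3-folds, the integrals of the
volume form over chains bounded by algebraic curves generate a field of infinite
transcendence degree. The curves may be taken on the surfaces of one linear system,
where they correspond to rigid stable sheaves. This strengthens the theorem of
Clemens and Voisin on the infinite generation of the Abel-Jacobi image in two ways.
Linear independence becomes algebraic independence, and the exceptional set shrinks
from a countable union of proper subvarieties of the moduli space to a countable set.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective Calabi-Yau 3-fold over $\C$, i.e.
\[
K_X\cong \oO_X,\quad H^1(X,\oO_X)=0,
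\]
and let $\Omega$ be a holomorphic volume form on $X$. The curves and sheaves counted in
Donaldson-Thomas theory are critical points of a potential obtained by integrating
$\Omega$. This paper concerns the critical values. We begin with the statement,
and then explain its background, its limits and its proof.

\subsection{Main result}
The statement involves the following two notions.

{\bf (i) Non-degenerate classes:}
Let $L$ be a very ample line bundle and $S\in |L|$ a smooth surface. We set
\[
V(S)=\Ker\left(H_2(S,\Q)\to H_2(X,\Q)\right),
\]
and regard it as a subspace of $H^2(S,\Q)$. For $\lambda\in V(S)_{\C}$ of type $(1,1)$,
the cup product with the Kodaira-Spencer class gives a map
\begin{align}\label{mu}
\mu_{\lambda}\colon H^0(S,N_{S/X})\to H^2(S,\oO_S).
\end{align}
Both sides have dimension $\dim|L|$. We call $\lambda$ \textit{non-degenerate} if
$\mu_\lambda$ is bijective. We say that $L$ \textit{satisfies} (V) if some smooth $S\in|L|$
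carries a non-degenerate class. By a theorem of Voisin, every ample line bundle
has a power satisfying (V). (See Theorem~\ref{thm:V}.)

{\bf (ii) Abel-Jacobi periods:}
Let $Z$ be a $\Q$-divisor on a smooth $S\in|L|$ whose class lies in $V(S)$ and is
non-degenerate. Then $Z=\partial\Gamma$ for a rational 3-chain $\Gamma$ in $X$, and we have the number
\begin{align}\label{period}
\int_{\Gamma}\Omega\in\C.
\end{align}
The set of all these numbers, as $S$, $Z$ and $\Gamma$ vary, is denoted by $\Per(X,L)$.

We prove the following.

\begin{thm}{\bf [Section~\ref{sec:main}]}\label{thm:main}
There is a countable set $\Sigma$ of isomorphism classes of Calabi-Yau 3-folds with
the following property. If $X\notin\Sigma$, then for every very ample $L$ satisfying
{\rm (V)} we have
\[
\trdeg_{\Q}\Q(\Per(X,L))=\infty.
\]
\end{thm}

Modulo the periods of closed 3-cycles, (\ref{period}) is the value on $\Omega$ of the
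Abel-Jacobi invariant of $Z$. This value vanishes on algebraically trivial cycles,
and the closed periods span a finite dimensional $\Q$-vector space.
Hence we obtain:

\begin{cor}\label{cor:main}
If $X\notin\Sigma$, the Abel-Jacobi image of the homologically trivial one cycles on $X$
has infinite rank modulo the image of the algebraically trivial ones.
\end{cor}

In a family over a curve with non-zero Kodaira-Spencer map, each isomorphism class
occurs at most countably often, by the local Torelli theorem. So
Theorem~\ref{thm:main} and Corollary~\ref{cor:main} apply to all but countably many
members of every such family, however special the family is.

\subsection{Motivation and Background}
Toda~\cite{To} expressed the Euler characteristics of stable pair spaces on a
local K3 surface through counts of sheaves supported on surfaces, with a view toward
the Katz-Klemm-Vafa formula. That formula was proved by Pandharipande-Thomas~\cite{PT},
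and Toda's multiple cover conjecture by Maulik-Thomas~\cite{MT}.
On a K3-fibered 3-fold, these results reduce the counts in fiber classes to counts of
Noether-Lefschetz points.

On any Calabi-Yau 3-fold, Noether-Lefschetz points in a linear system give
sheaves supported on surfaces. If $Z$ in (ii) is integral, then $\oO_S(Z)$ is a stable
sheaf on $X$. The map (\ref{mu}) is the obstruction to deforming the line bundle with $S$,
so non-degeneracy means that
\[
\Ext^1_X(\oO_S(Z),\oO_S(Z))=0.
\]
Such a sheaf is a reduced isolated point of its moduli space, and contributes $1$ to
the Donaldson-Thomas invariant~\cite{Th}. It is a critical point of a relative period of
$\Omega$, the analogue for surfaces of the holomorphic Chern-Simons functional
(cf.~\cite{DT}, \cite{Cl2}), and (\ref{period}) is the critical value.
The counting invariants do not change when $X$ is deformed. Theorem~\ref{thm:main} says that
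the critical values are very far from constant: for a fixed $L$,
they already contain infinitely many algebraically independent numbers.

The study of these numbers goes back to Griffiths~\cite{Gr}, who used them to
distinguish homological and algebraic equivalence on a general quintic.
Clemens~\cite{Cl1} proved that the Abel-Jacobi image of a very general quintic has infinite rank.
The closest result to ours is due to Voisin~\cite{V2}, who proved this for a very general
deformation of any non-rigid Calabi-Yau 3-fold, using the same Noether-Lefschetz cycles.
Her theorem concerns linear independence. It excludes a countable union of proper
analytic subsets of the deformation space, so it gives no information on a prescribed
subfamily. We do not know an earlier statement of algebraic independence, even for a
very general quintic.

Voisin's argument uses infinitesimal invariants in all the directions of moduli.
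We work along a single holomorphic arc, and use instead the Ax-Schanuel theorem
of~\cite{BCFN}, \cite{BT}. That theorem has been applied to Hodge loci in~\cite{BKU} and to
normal functions in~\cite{GZ}. The passage from rational to complex Noether-Lefschetz
classes follows Voisin's use of their density. The final countability argument is
modelled on Kirby's result~\cite{Ki} that Schanuel's conjecture has at most countably many
essential counterexamples.

\subsection{The exceptional set}
Our result falls short of the statement one expects.

\begin{conj}
Theorem~\ref{thm:main} holds with $\Sigma=\emptyset$.
\end{conj}

The set $\Sigma$ produced by the proof is not explicit. It contains every rigid Calabi-Yau 3-fold,
and we cannot show that any 3-fold defined over a number field lies outside it.
For those 3-folds the conjecture is a problem in transcendental number theory,
which our method does not address.

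\subsection{Outline of the proof of Theorem~\ref{thm:main}}
\mbox{}

{\bf Step 1.}
Consider a family $X_y$. Near a non-degenerate class, a relative homology class $\delta$ has a critical
value $F(\delta,y)$. It is holomorphic in $y$ and in the \textit{complex} class $\delta$, and
it lies in $\Per(X_y,L_y)$ when $\delta$ is rational. (cf.~Lemma~\ref{lem:F}.)

{\bf Step 2.}
Suppose that the functions $F(\delta,\cdot)$ with $\delta$ rational span a finite dimensional space.
By differentiating in $\delta$, we see that this space contains all the relative periods
along the critical arcs of general complex classes. These arcs are typical intersections,
so the Ax-Schanuel theorem allows no further relation along them. This is a contradiction.
(cf.~Proposition~\ref{prop:lin}.)

{\bf Step 3.}
For rational classes the critical loci are algebraic. A second use of the Ax-Schanuel theorem
turns linear independence into algebraic independence along any arc.
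(cf.~Theorem~\ref{thm:arc}.)

{\bf Step 4.}
Outside a countable set of points, all the algebraic relations among the numbers $F(\delta,y)$
persist along some arc through $y$. So Step~3 applies.

\subsection{Plan of the paper}
Section~\ref{sec:hodge} lists the results from Hodge theory that we use.
Section~\ref{sec:NL} introduces the functions $F(\delta,y)$.
Their linear independence is proved in Section~\ref{sec:lin}, and their algebraic independence in
Section~\ref{sec:alg}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}.

\subsection{Notation and Convention}
Varieties and algebraic groups are over $\C$. A \textit{variation} is an admissible,
graded polarizable variation of rational mixed Hodge structure which has an integral structure.
The fiber of a variation $\bW$ at the base point is written $W$.
An \textit{arc} is a non-constant holomorphic map from a disc $\Delta$.
Given a subspace $H\subset M$, we identify $\Hom(M/H,H)$ with the subgroup of $\GL(M)$
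acting trivially on $H$ and on $M/H$.

\section{Results from Hodge theory}\label{sec:hodge}

This section fixes the form in which we quote known results. Throughout,
$\bW$ is a variation on a smooth connected variety $Y$. We write $G$ for the
\textit{connected monodromy group}, i.e. the identity component of the Zariski closure of
the image of $\pi_1(Y)$ in $\GL(W_{\C})$.

\subsection{Monodromy}
\begin{thm}\label{thm:hodge}
\mbox{}
\begin{enumerate}
\item[(i)] {\bf \cite{SZ}, \cite{Sa}} The space $H^0(Y,\bW)$ has a mixed Hodge structure
such that its inclusion into each fiber is a morphism of mixed Hodge structures.
\item[(ii)] {\bf \cite[Proposition~1.13]{De2}} If $\bW$ is pure, then $\bW_{\C}$ is a direct sum of
irreducible local systems, each compatible with the Hodge decomposition.
In particular $G$ is reductive.
\item[(iii)] {\bf \cite[Theorem~1]{An}} Call a point \textit{Hodge generic} if its Mumford-Tate group is
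the generic one. The other points form, locally, a countable union of proper analytic subsets.
At a Hodge generic point, $G$ is a normal subgroup of the Mumford-Tate group.
\end{enumerate}
\end{thm}

\subsection{The Ax-Schanuel theorem}
Let $\mathcal{W}$ be the algebraic vector bundle with regular singular connection attached to $\bW$.
Its frame bundle consists of the pairs $(y,\phi)$, where $\phi\colon W_{\C}\to\mathcal{W}_y$ is an isomorphism.
Parallel transport from the base point defines a horizontal leaf, and we let $P$ be
the Zariski closure of this leaf. It is a principal bundle over $Y$ under the Zariski closure
of the monodromy group. In particular it is smooth and irreducible, $G$ acts on it, and
\[
\dim P=\dim Y+\dim G.
\]

\begin{thm}{\bf \cite[Theorem~1.1]{BT}, cf.~\cite{BCFN}}\label{thm:AS0}
Let $Q\subset P$ be a closed subvariety, and $R$ an irreducible analytic component of its intersection
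with the leaf. If $\dim Q-\dim R<\dim G$, then the projection of $R$ is not Zariski dense in $Y$.
\end{thm}

Taking for $Q$ the closure of an arc in the leaf, we get the form that we need.

\begin{cor}\label{thm:AS}
Let $\alpha\colon\Delta\to Y$ be an arc with Zariski dense image, and $C\subset P$ the Zariski closure of a lift of $\alpha$
to the leaf. Then $\dim C\ge\dim G+1$.
\end{cor}

\section{Noether-Lefschetz loci as critical loci}\label{sec:NL}

Here we construct the critical value functions, and determine the part of the
monodromy of relative homology that will be needed.

\subsection{Relative periods}
By a \textit{family} we mean a smooth projective morphism $\pi\colon\xX\to Y$ with Calabi-Yau 3-fold fibers $X_y$,
over a smooth connected variety, together with a $\pi$-very ample line bundle $L$ and a nowhere vanishing
algebraic relative 3-form $\Omega$. The family is \textit{varying} if the line
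$\C\Omega_y\subset H^3(X_y,\C)$ is not invariant under local parallel transport.

Let $p\colon B\to Y$ be the space of smooth members $S_z$ of the linear systems $|L_y|$. It is
open in a projective bundle over $Y$. The Lefschetz hyperplane theorem gives $H_3(S_z,\Q)=0$.
So there is an exact sequence of variations on $B$,
\begin{align}\label{seq}
0\to\bH\to\bM\stackrel{\partial}{\to}\bV\to0,
\end{align}
whose fibers at $z$, with $y=p(z)$, are
\[
H_3(X_y,\Q)(-1),\quad H_3(X_y,S_z;\Q)(-1),\quad V(S_z)(-1).
\]
(See~\cite{SZ}, \cite{Sa} for admissibility.) The variations $\bH$ and $\bV$ are pure of weights $-1$ and $0$.
The subspace $F^0\bV_z$ is the annihilator of $H^{2,0}(S_z)$, and the quotient by it is $H^2(S_z,\oO_{S_z})$.

The form $\Omega_y$ vanishes on $S_z$, so it defines a class in $F^3H^3(X_y,S_z)$. This gives an algebraic
section $\Omega$ of the bundle dual to $\bM$, which annihilates $F^0\bM$.
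For a local flat section $\delta$ of $\bM_{\C}$, we set
\[
W_{\delta}(z)=\int_{\delta}\Omega_{p(z)}.
\]
The tangent space at $z$ of the fiber of $p$ is $H^0(S_z,N_{S_z/X_y})$. Contraction with $\Omega_y$
identifies it with $H^{2,0}(S_z)$. By Stokes' theorem, for a vector $v$ in this space we have
\begin{align}\label{stokes}
\partial_vW_{\delta}=\pm\int_{\partial\delta}\iota_v\Omega_y.
\end{align}
Hence $z$ is a critical point of $W_\delta$ along the fiber of $p$ exactly when $\partial\delta\in F^0\bV_z$.

We also use the following construction for $k\ge1$. Let $B^{(k)}$ be the $k$-fold fiber product of $B$ over $Y$.
We take the direct sum of the $k$ pull-backs of (\ref{seq}), and push it out by the sum map $\bH^{\oplus k}\to\bH$.
The result is an exact sequence of variations on $B^{(k)}$,
\begin{align}\label{seqk}
0\to\bH\to\bM^{(k)}\stackrel{\partial}{\to}\bV_1\oplus\cdots\oplus\bV_k\to0.
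\end{align}
The sum of the $k$ copies of $\Omega$ descends to $\bM^{(k)}$ and annihilates $F^0$. We again call it $\Omega$.

\subsection{Charts}
The geometric input of the paper is the following theorem of Voisin.

\begin{thm}{\bf \cite{V1}, \cite{V2}, \cite[Proposition~2]{V3}}\label{thm:V}
Every ample line bundle on a Calabi-Yau 3-fold has a very ample power satisfying {\rm (V)}.
\end{thm}

\begin{defi}\label{def:chart}
A \textit{chart} for a family consists of a connected analytic open set $D\subset Y$, an open set $B_0\subset p^{-1}(D)$ with a
flat trivialization of {\rm (\ref{seq})} on it, a connected open set $U\subset V_{\C}$ meeting $V_{\R}$, and a holomorphic map
\[
b\colon U\times D\to B_0.
\]
We require that, for all $(\gamma,y)\in U\times D$, the section $\gamma \bmod F^0$ of the bundle $\bV_{\C}/F^0$ has
$b(\gamma,y)$ as its only zero on $B_0\cap p^{-1}(y)$, and that its derivative along the fiber of $p$ is invertible there.
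\end{defi}

A chart pulls back under a morphism $Y_1\to Y$ to a chart over any connected open subset of the preimage of $D$.

\begin{lem}\label{lem:chart}
If $L_{y_0}$ satisfies {\rm (V)}, then there is a chart with $y_0\in D$. For every chart, the map $b$ is a submersion.
\end{lem}
\begin{proof}
Non-degeneracy is a Zariski open condition on $\lambda$. So there are $z_0\in p^{-1}(y_0)$ and a \textit{real}
non-degenerate $(1,1)$-class $\gamma_0\in V(S_{z_0})_{\R}$. By Griffiths' formula for the derivative of the period map,
the derivative of $\gamma_0\bmod F^0$ along the fiber at $z_0$ is $\pm\mu_{\gamma_0}$. The implicit function theorem now gives the chart.

The derivative of $\gamma\bmod F^0$ with respect to $\gamma$ is the projection $V_{\C}\to V_{\C}/F^0$, which is onto.
Hence the derivative of $b$ with respect to $\gamma$ maps onto the tangent space of the fiber of $p$.
Since $p(b(\gamma,y))=y$, the second statement follows.
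\end{proof}

Given a chart, we set $\widetilde U=\partial^{-1}(U)\subset M_{\C}$, and define the holomorphic function
\[
F\colon\widetilde U\times D\to\C,\quad F(\delta,y)=W_{\delta}(b(\partial\delta,y)).
\]
We write $F_\delta=F(\delta,\cdot)$, and $\widetilde U_{\Q}=\widetilde U\cap M$ for the set of rational points.

\begin{lem}\label{lem:F}
\mbox{}
\begin{enumerate}
\item[(i)] For $\delta\in\widetilde U_{\Q}$ and $y\in D$, we have $F(\delta,y)\in\Per(X_y,L_y)$.
\item[(ii)] For $\delta\in\widetilde U$ and $\epsilon\in M_{\C}$, we have
\[
\frac{d}{ds}\Big|_{s=0}F(\delta+s\epsilon,y)=W_{\epsilon}(b(\partial\delta,y)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $S$ be the surface corresponding to $b(\partial\delta,y)$. The class $\partial\delta$ is rational and lies in $F^0$.
So it has type $(1,1)$ on $S$, and it is non-degenerate by Definition~\ref{def:chart}. By the Lefschetz theorem it
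is the class of a $\Q$-divisor $Z$. Adding a 3-chain in $S$ to a representative of $\delta$, we obtain a chain with boundary $Z$.
This does not change the integral of $\Omega_y$.

(ii) The function $W_\delta$ is linear in $\delta$. As $s$ varies, the point $b(\partial\delta+s\partial\epsilon,y)$ moves in the fiber of $p$.
By (\ref{stokes}), this motion does not contribute to the derivative.
\end{proof}

\subsection{Monodromy of the linear system}
The following lemma is a consequence of classical Lefschetz theory.

\begin{lem}\label{lem:mon}
Suppose that $L_y$ satisfies {\rm (V)}. Let $G_0\subset\GL(M_{\C})$ be the connected monodromy group of $\bM$ on the fiber $p^{-1}(y)$.
Then $G_0$ acts trivially on $H_{\C}$, maps onto $\SO(V_{\C})$, and contains $\Hom(V_{\C},H_{\C})$.
\end{lem}
\begin{proof}
Let $\overline G_0$ be the Zariski closure of the whole monodromy group. It acts trivially on $H_{\C}$.
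By~\cite[Section~4.4]{De1}, its image in $\mathrm{O}(V_{\C})$ is either finite or everything. If it were finite,
Theorem~\ref{thm:hodge}~(i) on a finite cover would make the Hodge filtration of $\bV$ locally constant. Then all the maps
$\mu_\lambda$ would vanish, contrary to (V). So the image is $\mathrm{O}(V_{\C})$. Since $\dim V\ge 2\dim|L_y|\ge 3$,
the representation $V_{\C}$ of $\SO(V_{\C})$ is irreducible.

The kernel of $\overline G_0\to\mathrm{O}(V_{\C})$ is a closed subgroup of $\Hom(V_{\C},H_{\C})$, hence a linear subspace.
It is stable under $\mathrm{O}(V_{\C})$, so it equals $\Hom(V_{\C},H')$ for a subspace $H'\subset H_{\C}$.
Suppose that $H'\ne H_{\C}$. The action of $\overline G_0$ on $M_{\C}/H'$ factors through the reductive group $\mathrm{O}(V_{\C})$.
Hence $H_{\C}/H'$ has an invariant complement, and there is a non-zero invariant linear form $\eta$ on $M_{\C}$.

Take a Lefschetz pencil, with thimbles $\Delta_j\in M$ and vanishing cycles $v_j=\partial\Delta_j$, where $v_j^2=-2$.
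The Picard-Lefschetz transformations act on $M$ by
\[
\delta\mapsto\delta\pm\langle\partial\delta,v_j\rangle\Delta_j.
\]
Hence $\eta(\Delta_j)=0$ for all $j$. But the thimbles span $H_3(X,S;\Q)$, see~\cite{La}.
So $\eta=0$, a contradiction.
\end{proof}

\section{Linear independence}\label{sec:lin}

The aim of this section is the following proposition.

\begin{prop}\label{prop:lin}
For any chart of a varying family, the functions $F_\delta$ with $\delta\in\widetilde U_{\Q}$ span an infinite dimensional
subspace of $\oO(D)$.
\end{prop}

We may pull the chart back to a smooth algebraic curve which meets $D$ and over which the family is still varying.
So we assume that $\dim Y=1$. We first bound from below the span of the relative periods along general critical arcs.

\subsection{Periods along general critical arcs}
Fix $k\ge1$. For $\underline\gamma=(\gamma_1,\ldots,\gamma_k)\in U^k$, we define
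\[
a_{\underline\gamma}\colon D\to B^{(k)},\quad a_{\underline\gamma}(y)=(b(\gamma_1,y),\ldots,b(\gamma_k,y)).
\]
For $\epsilon\in M^{(k)}_{\C}$, let $w_\epsilon\in\oO(D)$ be the value of $\Omega$ on $\epsilon$ at $a_{\underline\gamma}(y)$.
If $\epsilon$ is the class of $(\epsilon_1,\ldots,\epsilon_k)$, then
\begin{align}\label{weps}
w_\epsilon(y)=\sum_{j=1}^kW_{\epsilon_j}(b(\gamma_j,y)).
\end{align}

\begin{lem}\label{lem:key}
There is $\underline\gamma\in U^k$ such that $w_\epsilon\equiv0$ implies $\partial\epsilon=0$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:chart}, the map $(\underline\gamma,y)\mapsto a_{\underline\gamma}(y)$ is a submersion to $B^{(k)}$.
So we can choose $\underline\gamma$ such that the image of $a=a_{\underline\gamma}$ contains a Hodge generic point of $\bM^{(k)}$.
Then all but countably many points of this image are Hodge generic.
Let $Z$ be the smooth locus of the Zariski closure of $a(D)$. We replace $D$ by a small disc with $a(D)\subset Z$,
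and take a Hodge generic point of $a(D)$ as the base point.

Let $G_B$ and $G_Z$ be the connected monodromy groups of $\bM^{(k)}$ on $B^{(k)}$ and on $Z$.
The base point is Hodge generic for both. By Theorem~\ref{thm:hodge}~(iii), both groups are normal in its
Mumford-Tate group. Hence
\begin{align}\label{normal}
G_Z\mbox{ is a normal subgroup of }G_B.
\end{align}
To lighten the notation, in the rest of this proof $H$ and $V_j$ denote the complexified fibers. We set
\[
K=G_Z\cap\Hom(V_1\oplus\cdots\oplus V_k,H),
\]
which is a linear subspace. We divide the argument into three steps.

{\bf Step 1.} \textit{We have $K=\bigoplus_j\Hom(V_j,H_j)$ for subspaces $H_j\subset H$. For each $j$, the form $\Omega_y$ is
non-zero on $H_j$ for some $y\in D$.}

The fiber of $B^{(k)}\to Y$ is a product of $k$ copies of the fiber of $p$. By Lemma~\ref{lem:mon},
$G_B$ contains a subgroup acting trivially on $H$ and mapping onto $\prod_j\SO(V_j)$. This subgroup normalizes $K$ by (\ref{normal}).
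The $V_j$ are pairwise non-isomorphic irreducible representations of $\prod_j\SO(V_j)$, so $K$ has the stated form.
Since $G_Z$ normalizes $K$, it preserves each $H_j$.

By Lemma~\ref{lem:mon}, $G_B$ also contains $\Hom(V_j,H)$. For $g\in G_Z$ and $u\in\Hom(V_j,H)$, the commutator of $g$ and $u$ is
\[
g|_H\circ u\circ(g|_{V_j})^{-1}-u,
\]
and it lies in $K$ by (\ref{normal}). So $G_Z$ acts trivially on $V_j^\vee\otimes(H/H_j)$. If $H/H_j\neq 0$, this means that $g$ acts on $V_j$
and on $H/H_j$ by one and the same scalar. The scalar is $\pm1$ as $g|_{V_j}$ is orthogonal, and it is $1$ as $G_Z$ is connected.
Thus $G_Z$ acts trivially on $H/H_j$.

Suppose that $\Omega_y$ vanishes on $H_j$ for all $y\in D$. Then $\Omega_y$ lies in the $G_Z$-invariant part of $H^3(X_y,\C)$.
By Theorem~\ref{thm:hodge}~(i), applied on a finite cover of $Z$, this part is a constant Hodge structure.
The line $\C\Omega_y$ is its $(3,0)$-component, so it is constant on $D$. This contradicts the assumption that the family is varying.

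{\bf Step 2.} \textit{Let $P\to Z$ be the bundle of Section~\ref{sec:hodge} for $\bM^{(k)}$, and $C\subset P$ the Zariski closure of the
horizontal lift $\widetilde a$ of $a$ through the identity frame. Then $C$ is stable under $K$.}

A frame $\phi\in P$ respects (\ref{seqk}), so it induces a frame of $\bigoplus_j\bV_j$. Consider the closed algebraic subset
\[
I=\{(z,\phi)\in P:\phi(\gamma_1,\ldots,\gamma_k)\in F^0\}.
\]
It contains $C$. Let $\Lambda$ be a small piece of the leaf around a point of $\widetilde a(D)$.
By Definition~\ref{def:chart}, the set $I\cap\Lambda$ is contained in $\widetilde a(D)$, so it has dimension one.
The submanifold $\Lambda$ has codimension $\dim G_Z$ in the smooth variety $P$.
Hence every irreducible component of $I$ through this point has dimension at most $\dim G_Z+1$.

On the other hand, $\dim C\ge\dim G_Z+1$ by Corollary~\ref{thm:AS}. So $C$ is an irreducible component of $I$.
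The group $K$ acts trivially on $\bigoplus_jV_j$, hence it preserves $I$. Being connected, it preserves $C$.

{\bf Step 3.} \textit{End of the proof.}

Suppose that $w_\epsilon\equiv0$. The function $(z,\phi)\mapsto\Omega(\phi(\epsilon))$ is regular on $P$ and vanishes on $\widetilde a(D)$,
so it vanishes on $C$. By Step~2, we get $w_{\epsilon+u(\partial\epsilon)}\equiv0$ for all $u\in K$.
If the $j$-th component of $\partial\epsilon$ were non-zero, then $u(\partial\epsilon)$ would take every value in $H_j$.
Then $w_h\equiv0$ for all $h\in H_j$, contrary to Step~1.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}
Let $\eE\subset\oO(D)$ be the span in question, and suppose that it is finite dimensional.
Then $\eE$ is cut out in $\oO(D)$ by relations of the form
\begin{align}\label{rel}
c_1f(y_1)+\cdots+c_mf(y_m)=0,\quad c_i\in\C,\ y_i\in D.
\end{align}
For each such relation, the holomorphic function $\delta\mapsto\sum_ic_iF(\delta,y_i)$ vanishes on $\widetilde U_{\Q}$.
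By continuity it vanishes on the non-empty open subset $\widetilde U\cap M_{\R}$ of $M_{\R}$. Since $\widetilde U$ is connected,
it vanishes identically, and so do its derivatives. By Lemma~\ref{lem:F}~(ii), we conclude that
\[
W_\epsilon(b(\gamma,\cdot))\in\eE\quad\mbox{ for all }\gamma\in U,\ \epsilon\in M_{\C}.
\]
Hence $\eE$ contains all the functions (\ref{weps}). By Lemma~\ref{lem:key}, we have $\dim\eE\ge k\dim V$ for every $k$.
This is a contradiction. \qed

\section{Algebraic independence}\label{sec:alg}

We now prove the functional version of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:arc}
Take a chart of a varying family, and an arc $\alpha\colon\Delta\to D$ whose image is Zariski dense in $Y$.
Then the functions $F_\delta\circ\alpha$, $\delta\in\widetilde U_{\Q}$, generate a field of infinite transcendence degree over $\C$.
\end{thm}

Let $\Pi\subset\oO(D)$ be the finite dimensional space of the closed periods $y\mapsto\int_h\Omega_y$, $h\in H_{\C}$.
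Fix $n\ge1$. By Proposition~\ref{prop:lin}, there are $\delta_1,\ldots,\delta_n\in\widetilde U_{\Q}$ such that
\begin{align}\label{indep}
F_i=F_{\delta_i},\ 1\le i\le n,\ \mbox{ are linearly independent modulo }\Pi.
\end{align}
We will show that
\begin{align}\label{bound}
\trdeg_{\C}\C(F_1\circ\alpha,\ldots,F_n\circ\alpha)\ge n+1-\dim Y.
\end{align}
Since $n$ is arbitrary, this proves the theorem. Both (\ref{indep}) and (\ref{bound}) are unaffected by shrinking $D$ and $\Delta$.

\subsection{The variation $\bE$}
Set $\gamma_i=\partial\delta_i$. It is non-zero, since it is non-degenerate. By the theorem of Cattani-Deligne-Kaplan~\cite{CDK},
the component of the locus of Hodge classes of $\bV$ through the point $(b(\gamma_i,\alpha(0)),\gamma_i)$ is an algebraic variety,
finite over $B$. By Definition~\ref{def:chart}, near this point it is the graph of $b(\gamma_i,\cdot)$. So it is \'etale over $Y$ there.

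We take the \'etale loci of these $n$ varieties and a component of their fiber product over $Y$, and replace $Y$ by the result.
Then $(b(\gamma_i,\cdot))_i$ extends to a morphism $Y\to B^{(n)}$, along which each $\gamma_i$ is a global flat section of $\bV_i$
of type $(0,0)$. The arc $\alpha$ lifts after shrinking $\Delta$, and is still Zariski dense.
The preimage of $\bigoplus_i\Q\gamma_i$ in (\ref{seqk}) is a variation on $Y$,
\[
0\to\bH\to\bE\to\Q^{\oplus n}\to0.
\]
Over $D$, the $\delta_i$ are flat sections of $\bE$ lifting the standard basis, and $\Omega(\delta_i)=F_i$.
After a further finite \'etale cover, the Zariski closure $G$ of the monodromy group of $\bE$ is connected.

By Theorem~\ref{thm:hodge}~(ii), $\bH_{\C}$ is a sum of irreducible local systems compatible with the Hodge decomposition.
The form $\Omega$ is non-zero on only one Hodge component of $\bH_{\C}$, and this component has rank one.
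So $\Omega$ vanishes on all the summands but one, which we call $\mathbb{S}$.
Let $e$ be the projector of $\bH_{\C}$ onto $\mathbb{S}$. It is flat, it has type $(0,0)$, and
\begin{align}\label{proj}
\Omega\circ e=\Omega\quad\mbox{ on }\bH_{\C}.
\end{align}
We write $S_0$ for the fiber of $\mathbb{S}$ at the base point.

\subsection{The unipotent part of the monodromy}
Let $N\subset G$ be the kernel of the action on $H_{\C}$. The map $u\mapsto(u\delta_i-\delta_i)_i$ identifies $N$
with a $G$-stable linear subspace of $H_{\C}^{\oplus n}$.

\begin{lem}\label{lem:unip}
The projection $e^{\oplus n}\colon N\to S_0^{\oplus n}$ is surjective.
\end{lem}
\begin{proof}
Since $S_0$ is irreducible, the image is $S_0\otimes C'$ for a subspace $C'\subset\C^n$. Suppose that a non-zero
$c=(c_i)\in\C^n$ annihilates $C'$, and set $\delta_c=\sum_ic_i\delta_i$. The algebraic cocycle
\[
G\to S_0,\quad g\mapsto e(g\delta_c-\delta_c)
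\]
vanishes on $N$. So it descends to $G/N$, which is reductive by Theorem~\ref{thm:hodge}~(ii). Hence it is a coboundary:
there is $h\in S_0$ with
\begin{align}\label{cob}
e(g\delta_c-\delta_c)+(gh-h)=0\quad\mbox{ for all }g\in G.
\end{align}

We deduce from (\ref{cob}) that $\sum_ic_iF_i\in\Pi$. Let $A=H^0(Y,\End\bH)$. It is a Hodge structure of weight zero by
Theorem~\ref{thm:hodge}~(i), and $e\in F^0A_{\C}$. We push out $A\otimes\bE$ by the evaluation map $A\otimes\bH\to\bH$,
and obtain a variation
\[
0\to\bH\to\bF\to A\otimes\Q^{\oplus n}\to0.
\]
By (\ref{cob}), the element $[e\otimes\delta_c]+h$ of the fiber of $\bF_{\C}$ is monodromy invariant.
So $e\otimes c$ lies in the image of the complexification of the map
\[
H^0(Y,\bF)\to A\otimes\Q^{\oplus n}.
\]
This is a morphism of mixed Hodge structures by Theorem~\ref{thm:hodge}~(i), and $e\otimes c\in F^0$.
By strictness, $e\otimes c$ has an invariant lift $\xi$ which lies in $F^0\bF_y$ for every $y$. Over $D$ we can write
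\[
\xi=[e\otimes\delta_c]+h_1,\quad h_1\in H_{\C}.
\]

For $y\in D$, choose a lift $\sigma\in F^0\bE_y$ of $c$. Then $\delta_c-\sigma\in H_{\C}$, and
\[
\xi-[e\otimes\sigma]=e(\delta_c-\sigma)+h_1
\]
lies in $H_{\C}\cap F^0\bF_y=F^0\bH_y$. We apply $\Omega_y$, which annihilates $F^0\bH_y$ and $\sigma$.
Using (\ref{proj}), we obtain
\[
\sum_ic_iF_i(y)+\int_{h_1}\Omega_y=0.
\]
This contradicts (\ref{indep}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arc}}
Let $P\to Y$ be the bundle of Section~\ref{sec:hodge} for $\bE$. We define the morphism
\[
w\colon P\to\C^n,\quad w(y,\phi)=\left(\Omega_y(\phi\delta_1),\ldots,\Omega_y(\phi\delta_n)\right).
\]
For $u=(u_i)\in N\subset H_{\C}^{\oplus n}$, we have
\[
w(y,\phi u)=w(y,\phi)+\left(\Omega_y(\phi u_i)\right)_i.
\]
The frame $\phi$ is a parallel transport composed with an element of $G$. So the linear form $\Omega_y\circ\phi$ on $H_{\C}$
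factors through $e$, and it is non-zero on $S_0$. By Lemma~\ref{lem:unip}, $w$ is therefore a submersion at every point.
In particular all its fibers have dimension $\dim Y+\dim G-n$.

Let $C\subset P$ be the Zariski closure of the horizontal lift of $\alpha$. On this lift, $w$ equals $(F_i\circ\alpha)_i$.
So the left hand side of (\ref{bound}) is $\dim\overline{w(C)}$. By Corollary~\ref{thm:AS}, we have
\[
\dim G+1\le\dim C\le\dim\overline{w(C)}+\dim Y+\dim G-n.
\]
This is (\ref{bound}). \qed

\section{Proof of the main result}\label{sec:main}

It remains to pass from functions to their values.

\subsection{A countable set of charts}
There are countably many families $\xX\to T$ whose Kodaira-Spencer maps are everywhere injective, such that every pair $(X,L)$,
with $X$ a Calabi-Yau 3-fold and $L$ very ample, is a fiber of one of them. Indeed, the linearly normal Calabi-Yau 3-folds
form an open subset of the Hilbert schemes of projective spaces. This subset is smooth by the Bogomolov-Tian-Todorov theorem,
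and the projective linear group acts on it with finite stabilizers. We take for $T$ locally closed slices transverse
to the orbits, small enough for $\Omega$ to exist.

For such a family, the local Torelli theorem says that $t\mapsto\C\Omega_t$ is an immersion.
So the restriction of the family to any positive dimensional smooth connected subvariety of $T$ is varying.

By Lemma~\ref{lem:chart} and second countability, the set of $t\in T$ such that $L_t$ satisfies (V) is covered by the domains $D$ of
countably many charts. Rescaling $\Omega$ changes the transcendence degree in Theorem~\ref{thm:main} by at most one.
By Lemma~\ref{lem:F}~(i), the theorem therefore follows from the next proposition.

\begin{prop}\label{prop:count}
Fix a chart of one of these families. For all $t\in D$ outside a countable set, the numbers $F(\delta,t)$, $\delta\in\widetilde U_{\Q}$,
generate a field of infinite transcendence degree over $\Q$.
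\end{prop}

\subsection{Proof of Proposition~\ref{prop:count}}
Let $R=\Q[x_\delta:\delta\in\widetilde U_{\Q}]$ be the polynomial ring, which is countable. For $f\in R$, let
$f(F)\in\oO(D)$ be the result of substituting $F_\delta$ for $x_\delta$. We define $\Sigma_D\subset D$ to be the set of points which
are isolated in
\[
\{f_1(F)=\cdots=f_m(F)=0\}
\]
for some $f_1,\ldots,f_m\in R$. There are countably many such analytic sets, and each has countably many isolated points.
So $\Sigma_D$ is countable.

Take $t\in D\setminus\Sigma_D$, and let
\[
\mathfrak p=\{f\in R:f(F)(t)=0\}.
\]
The ring of germs of holomorphic functions at $t$ is noetherian. So the ideal generated by the germs $f(F)$, $f\in\mathfrak p$,
is generated by finitely many of them, say $f_1(F),\ldots,f_m(F)$. Since $t\notin\Sigma_D$, the point $t$ is not isolated in their common
zero set. Hence this zero set contains an arc $\alpha\colon\Delta\to D$ with $\alpha(0)=t$, and then
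\[
f(F)\circ\alpha\equiv0\quad\mbox{ for all }f\in\mathfrak p.
\]
Thus every algebraic relation over $\Q$ among the numbers $F(\delta,t)$ also holds among the functions $F_\delta\circ\alpha$.
It follows that
\begin{align}\label{last}
\trdeg_{\Q}\Q\left(F(\delta,t):\delta\in\widetilde U_{\Q}\right)\ge
\trdeg_{\C}\C\left(F_\delta\circ\alpha:\delta\in\widetilde U_{\Q}\right).
\end{align}

Let $Y$ be the smooth locus of the Zariski closure of $\alpha(\Delta)$ in $T$. We replace $\Delta$ by a smaller disc, not necessarily
containing $0$, which maps into $Y$. This does not change the right hand side of (\ref{last}). The family over $Y$ is varying,
and the chart pulls back to a chart of it whose domain contains $\alpha(\Delta)$. By Theorem~\ref{thm:arc}, the right hand side
of (\ref{last}) is infinite. \qed

\medskip

Finally we let $\Sigma$ be the set of the isomorphism classes of the fibers $X_t$, where $t\in\Sigma_D$ and $D$ runs over the countably
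many charts chosen above. This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e, \textit{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part},
Compositio Math. \textbf{82} (1992), 1--24.

\bibitem{BT} B.~Bakker and J.~Tsimerman, \textit{Functional transcendence of periods and the geometric
Andr\'e-Grothendieck period conjecture}, arXiv:2208.05182.

\bibitem{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, \textit{On the distribution of the Hodge locus},
Invent. Math. \textbf{235} (2024), 441--487.

\bibitem{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \textit{A differential approach to Ax-Schanuel, I},
arXiv:2102.03384.

\bibitem{CDK} E.~Cattani, P.~Deligne and A.~Kaplan, \textit{On the locus of Hodge classes},
J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

\bibitem{Cl1} H.~Clemens, \textit{Homological equivalence, modulo algebraic equivalence, is not finitely generated},
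Publ. Math. IH\'ES \textbf{58} (1983), 19--38.

\bibitem{Cl2} H.~Clemens, \textit{Moduli schemes associated to $K$-trivial threefolds as gradient schemes},
J. Algebraic Geom. \textbf{14} (2005), 705--739.

\bibitem{De1} P.~Deligne, \textit{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{De2} P.~Deligne, \textit{Un th\'eor\`eme de finitude pour la monodromie},
in: Discrete groups in geometry and analysis, Progr. Math. \textbf{67} (1987), 1--19.

\bibitem{DT} S.~Donaldson and R.~P.~Thomas, \textit{Gauge theory in higher dimensions},
in: The geometric universe, Oxford Univ. Press (1998), 31--47.

\bibitem{GZ} Z.~Gao and S.-W.~Zhang, \textit{Rank of normal functions and Betti strata}, arXiv:2601.11805.

\bibitem{Gr} P.~Griffiths, \textit{On the periods of certain rational integrals I, II},
Ann. of Math. \textbf{90} (1969), 460--541.

\bibitem{Ki} J.~Kirby, \textit{Exponential algebraicity in exponential fields},
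Bull. Lond. Math. Soc. \textbf{42} (2010), 879--890.

\bibitem{La} K.~Lamotke, \textit{The topology of complex projective varieties after S.~Lefschetz},
Topology \textbf{20} (1981), 15--51.

\bibitem{MT} D.~Maulik and R.~P.~Thomas, \textit{Sheaf counting on local K3 surfaces},
Pure Appl. Math. Q. \textbf{14} (2018), 419--441.

\bibitem{PT} R.~Pandharipande and R.~P.~Thomas, \textit{The Katz-Klemm-Vafa conjecture for K3 surfaces},
Forum Math. Pi \textbf{4} (2016), e4.

\bibitem{Sa} M.~Saito, \textit{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990), 221--333.

\bibitem{SZ} J.~Steenbrink and S.~Zucker, \textit{Variation of mixed Hodge structure I},
Invent. Math. \textbf{80} (1985), 489--542.

\bibitem{Th} R.~P.~Thomas, \textit{A holomorphic Casson invariant for Calabi-Yau 3-folds, and bundles on K3 fibrations},
J. Differential Geom. \textbf{54} (2000), 367--438.

\bibitem{To} Y.~Toda, \textit{Stable pairs on local K3 surfaces}, J. Differential Geom. \textbf{92} (2012), 285--371.

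\bibitem{V1} C.~Voisin, \textit{Densit\'e du lieu de Noether-Lefschetz pour les sections hyperplanes des vari\'et\'es de
Calabi-Yau de dimension 3}, Internat. J. Math. \textbf{3} (1992), 699--715.

\bibitem{V2} C.~Voisin, \textit{The Griffiths group of a general Calabi-Yau threefold is not finitely generated},
Duke Math. J. \textbf{102} (2000), 151--186.

\bibitem{V3} C.~Voisin, \textit{On integral Hodge classes on uniruled or Calabi-Yau threefolds},
in: Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. \textbf{45} (2006), 43--73.

\end{thebibliography}

\end{document}
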